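\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\g}{\mathfrak{sl}_2}
\newcommand{\Sel}{{\rm Sel}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\done}{\hfill$\Box$\vspace{3mm}}

\begin{document}

\title{Modularity of odd Galois representations over finite rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} We prove that every odd two-dimensional representation of $G_\Q$ over a finite commutative ring of odd order is a subquotient of the torsion of a modular Jacobian $J_1(N)$. Nothing is assumed about its reduction, its image or its local behaviour. As a consequence we obtain a converse to the Eichler--Shimura relation for finite Galois modules of odd order.

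\section*{Modularity theorem}

Khare [K] proposed to prove the modularity of a $p$-adic representation by finding each of its reductions mod $p^n$ in the torsion of a modular Jacobian. This raises the question of which finite Galois modules can be found there at all. For the multiplicative group the corresponding question is answered by the Kronecker--Weber theorem. For irreducible representations over a finite field it is answered by Serre's conjecture [KW]. We show that, away from $2$, oddness is the only condition over any finite ring.

Let $c\in G_\Q$ be a complex conjugation. A two-dimensional representation $\rho$ is {\it odd} if $\det\rho(c)=-1$.

\begin{theorem}
Let $A$ be a finite commutative ring of odd order and $\rho:G_\Q\to GL_2(A)$ a continuous odd representation. Then there is an integer $N$ such that:
\begin{itemize}
\item the $G_\Q$-module $A^2$ is a subquotient of the torsion of $J_1(N)(\overline\Q)$;
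\item $\rho$ is unramified at the primes $\ell\nmid N|A|$, and there is a homomorphism from the weight $2$ Hecke algebra $\Z[T_\ell,\langle\ell\rangle:\ell\nmid N|A|]$ of level $\Gamma_1(N)$ to $A$ with
$$T_\ell\mapsto{\rm tr}\,\rho({\rm Frob}_\ell),\qquad \ell\langle\ell\rangle\mapsto\det\rho({\rm Frob}_\ell).$$
\end{itemize}
\end{theorem}

Say that a finite $G_\Q$-module $M$ {\it satisfies an Eichler--Shimura relation} if there are a commutative subring $A\subset{\rm End}_{G_\Q}(M)$ and a continuous character $d:G_\Q\to A^\times$, with $d(c)=-1$, such that
$$g+d(g)g^{-1}\ \hbox{ acts on $M$ as an element of $A$, for every }g\in G_\Q .$$
The modules $J_1(N)[m]$ have this property by the congruence relation and the Chebotarev theorem. The converse is as follows.

\begin{theorem}
A finite $G_\Q$-module of odd order is a subquotient of the torsion of some $J_1(N)$ if and only if it is a subquotient of a finite module satisfying an Eichler--Shimura relation.
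\end{theorem}

\noindent{\bf Remarks:}

1. Theorem 1 applies to the reductions mod $p^n$ of any continuous odd $\rho:G_\Q\to GL_2(\Z_p)$ with $p>2$. Here $\rho$ may be reducible, infinitely ramified, or not Hodge--Tate. It also applies to Kummer extensions. Let $K$ be a real abelian number field, $m$ odd, and $A=(\Z/m)[{\rm Gal}(K/\Q)]$. By Shapiro's lemma a class in $K^\times/K^{\times m}$ defines an odd triangular representation over $A$. So all $m$-th roots of elements of $K$ lie in the field generated by the torsion points of the $J_1(N)$.

2. Ramakrishna's lifting method [R] has been extended to reducible representations mod $p$ in [HR] and [FKP2], and to quotients of discrete valuation rings in [K], [KR], [CP] and recently [NP]. These results lift $\rho$ to a single newform, which requires $\rho$ to have suitable local lifts. In general it has none. For example, let $A=\Z/p^2$ and suppose that $\det\rho$ takes the value $1+p$ on an inertia group at a prime other than $p$. No ring $\Z_p[\zeta]$, with $\zeta\in\overline\Q_p$ a root of unity, maps to $A$ with $\zeta\mapsto1+p$. So several newforms must be used together, and the congruences among them must be controlled.

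3. Under Taylor--Wiles hypotheses on an irreducible reduction, statements like Theorem 1 can be read off from identifications of universal deformation rings with Hecke algebras, as in [Bo]. See [D] for pseudo-representations in some reducible cases. What is new here is the absence of hypotheses. In particular we allow a reduction with constituents $1$ and $\mu_p$, arbitrary ramification, and arbitrary extension classes.

4. We do not treat the prime $2$, and our $N$ involves auxiliary primes. Some control of $N$ is given in Theorem 4 at the end.

\section*{Proof}

Write $G=G_\Q$. Fix an odd prime $p$ and let $\varepsilon$ be the $p$-adic cyclotomic character, with Hodge--Tate weight $1$. By an {\it order} we mean a reduced local $\Z_p$-algebra that is finite and flat. Most of the work goes into the following statement.

\begin{theorem}
Let $A$ be a finite local ring of residue characteristic $p>2$ and let $\rho:G\to GL_2(A)$ be continuous and odd. There are an order $D$, an element $T\in D$, an injective ring homomorphism $A\to D/TD$, and a continuous $\rho':G\to GL_2(D)$ reducing to $\rho$ mod $T$, with the following property. Every specialisation of $\rho'$ along a map $D\to\overline\Q_p$ is irreducible, odd, finitely ramified, and potentially crystalline at $p$ with Hodge--Tate weights $0,1$.
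\end{theorem}

In Step 1 we choose $D$ so that $\rho$ lifts to $D$ locally and to $D/T^{14}$ globally. Step 2 is a form of the doubling method of [KLR] and [FKP1]. It removes the obstruction to lifting, except for a part coming from the cohomology of the image. In Step 3 we adapt the shrinking argument from Shafarevich's theorem on solvable groups ([NSW], \S9.6) to make the image large, without changing anything mod $T$. The cohomology of the image is then killed by $T^4$, which lets us lift modulo every power of $T$ in Step 4. In Step 5 we pass to characteristic $0$ on each component of $D$, by a variant of the relative deformation theory of [FKP1].

\subsection*{Step 1}

Let $k$ be the residue field of $A$, let $\rhobar$ be the reduction of $\rho$, and let $S$ consist of $p$ and the primes ramified in $\rho$. For $v\in S$ let $R_v$ be the universal framed deformation ring over $W(k)$ of the restriction of $\rhobar$ to a decomposition group $G_v$. We use three known facts, valid for every $\rhobar$.
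\begin{itemize}
\item For $v\ne p$, the ring $R_v$ is reduced and flat over $W(k)$, and $R_v[1/p]$ is equidimensional of dimension $4$ ([S], Theorem 2.5). Call its regular closed points {\it good}. They are Zariski dense.
\item The ring $R_p$ is reduced and flat over $W(k)$. Call a closed point of $R_p[1/p]$ {\it good} if it is potentially crystalline with Hodge--Tate weights $0,1$. As $p>2$, these points are Zariski dense ([BIP], \S1 and \S6, completing [EP]).
\item The good points at $p$ of a given inertial type are the closed points of a regular quotient of $R_p[1/p]$ of dimension $5$ ([Ki], Theorem 3.3.8).
\end{itemize}

\begin{lemma}
There are an order $D$, a non-zero-divisor $T$ in its maximal ideal, a homomorphism $A\to D/T^{14}$, a character $\delta:G\to D^\times$, and representations $r_v:G_v\to GL_2(D)$ of determinant $\delta$ for $v\in S$, such that:
\begin{itemize}
\item the composite $A\to D/T$ is injective;
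\item $\delta\varepsilon^{-1}$ has finite order and is unramified outside $S$;
\item $\delta$ and $r_v$ reduce mod $T^{14}$ to $\det\rho$ and $\rho|_{G_v}$;
\item every $\overline\Q_p$-specialisation of $r_v$ is good.
\end{itemize}
\end{lemma}

\pf The primes of $R_v$ defined by good points have intersection $0$. By compactness, finitely many of them have intersection inside the open kernel of $R_v\to A$. The quotient by this finite intersection is an order $B_v$ mapping to $A$.

Let $\Delta$ be the $p$-part of the image of $\varepsilon^{-1}\det\rho$ in $A^\times$. Then $\varepsilon^{-1}\det\rho$ has a tautological lift to $W(k)[\Delta]^\times$, and we let $\delta$ be its product with $\varepsilon$. Choose also an order $C=W(k)[z_1,\dots,z_r]/(z_i^j-p^j)_i$ surjecting onto $A$. The tensor product $B$ over $W(k)$ of $C$, $W(k)[\Delta]$ and the $B_v$ is an order, and $A=B/I$ for an ideal $I$. Let $r_v$ be the tautological representation over $B_v$, twisted by the unique character $G_v\to1+I$ that makes its determinant $\delta$. This character is finite on inertia, so the specialisations stay good.

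The ring $D$ is a section of the deformation to the normal cone of $I$. Choose $a,l\geq1$ with $p^a\in I$ and $I^l\subset p^aI$, and put
$$D=B[T,\,IT^{-14}]\ \subset\ B[1/p][T]/(T^{14l}-p^a).$$
For $z\in I$ we have $(zT^{-14})^l\in I$. So $D$ is an order, and $I\subset T^{14}D$.

The ideal $TD$ is the sum of the groups $I^iT^{j-14i}$ with $i\ge0$ and $j\ge1$. The ambient ring is graded by the exponent of $T$ mod $14l$. The terms of degree $0$ are the $I^ip^{-an}$ with $14i=j+14ln$. If $n<0$, such a term lies in $p^aB\subset I$. If $n\ge0$, then $i>ln$ and the term again lies in $I$. Thus $B\cap TD=I$. \done

From now on coefficient rings are local $D$-algebras, and {\it all representations have determinant $\delta$}.

\subsection*{Step 2}

Let $e,h,f$ be the usual basis of $\g$, and put $x(a)=1+ae$, $y(a)=1+af$. For an ideal $\mathfrak a$, let $SL_2(\mathfrak a)$ be the principal congruence subgroup. Put $G_0=\ker\delta\cap\ker\varepsilon$. A representation $\varrho$ of $G$ is {\it $\mathfrak a$-full} if $\varrho(G_0)\supset SL_2(\mathfrak a)$.

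Let $\mathfrak a$ be a proper ideal of a finite local ring. Commutators induce the Lie bracket on the groups $\g(\mathfrak a^i/\mathfrak a^{i+1})$, and $\g$ is perfect since $p>2$. Hence $SL_2(\mathfrak a)$ has abelianisation $\g(\mathfrak a/\mathfrak a^2)$, and {\it $\mathfrak a$-fullness can be checked mod $\mathfrak a^2$}.

For a prime $q\notin S$, let $\sigma_q\in G_q$ be an arithmetic Frobenius and $\tau_q$ a generator of the pro-$p$ quotient of inertia. Suppose that $q$ and $\delta(\sigma_q)$ are $1$ in the residue field. A representation of $G_q$ is {\it special with parameter $s$} if, for some $s'$, it is conjugate to the tame representation
\begin{equation}\label{special}
\sigma_q\mapsto\delta(\sigma_q)^{1/2}\,x(s)\,{\rm diag}(q^{1/2},q^{-1/2}),\qquad\tau_q\mapsto x(s').
\end{equation}
Special representations lift along every surjection of coefficient rings.

A {\it lifting problem} consists of a finite local ring $\Lambda$, an ideal $J$ with $J^2=0$, a finite set of primes $\Sigma\supset S$, a representation $\varrho:G_\Sigma\to GL_2(\Lambda/J)$, and lifts $r_v$ of $\varrho|_{G_v}$ to $\Lambda$ for $v\in\Sigma$. Here $G_\Sigma$ is the largest quotient of $G$ unramified outside $\Sigma$ and $\infty$. Put $V=\g(J)$ and $V^*={\rm Hom}(V,\mu_{p^\infty})$. A {\it solution} is a lift $G\to GL_2(\Lambda)$ of $\varrho$ whose restriction to $G_v$ is conjugate to $r_v$ under $1+V$ for each $v\in\Sigma$. It may ramify outside $\Sigma$.

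A set-theoretic lift of $\varrho$ gives a $2$-cocycle, and the $r_v$ trivialise it locally. This defines a class
$$o\in H^2_c(G_\Sigma,V)=H^1(G_\Sigma,V^*)^\vee,$$
where the equality is Poitou--Tate duality ([N], \S5.4) and $\vee$ denotes the Pontryagin dual. We use the following standard properties.
\begin{itemize}
\item $o=0$ if and only if there is a solution unramified outside $\Sigma$.
\item Replacing $r_v$ by $(1+z)r_v$ adds the local Tate pairing $\langle z,\cdot\rangle_v$ to $o$.
\item Adding to $\Sigma$ a prime with an unramified lift does not change the values of $o$ on $H^1(G_\Sigma,V^*)$.
\item $o$ is functorial in $(\Lambda,J)$.
\end{itemize}

Choose $m$ with $p^m\Lambda=0$ and a generator of $\mu_{p^m}$. Normalise every $\tau_q$ to multiply $q^{1/p^m}$ by this generator. If $q\equiv1$ mod $p^m$ and $G_q$ acts trivially on $V$, then, up to a sign independent of $q$,
\begin{equation}\label{tame}
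\langle z,\phi\rangle_q=\phi(\sigma_q)(z(\tau_q))-\phi(\tau_q)(z(\sigma_q)).
\end{equation}

Put $G_1=G_0\cap\ker\varrho$ and $\Gamma=G/G_1$. We call the elements of $H^1(\Gamma,V^*)\subset H^1(G_\Sigma,V^*)$ {\it inflated}.

\begin{lemma}
{\rm (a)} Suppose there are a set $\mathcal S$ of non-units of $\Lambda$ and an ideal $J'$ with
$$\mathcal SJ=0,\qquad J'J=0,\qquad J=\textstyle\sum_{s\in\mathcal S}sJ'.$$
Suppose that $\varrho$ is full for the ideal generated by $\mathcal S$, and that $o$ vanishes on inflated classes. Then there is a solution which, at each prime outside $\Sigma$, is unramified or special with parameter in $\mathcal S+J$.

{\rm (b)} Suppose instead that $o=0$. Then there is a $J$-full solution which, at each prime outside $\Sigma$, is unramified or special.
\end{lemma}

\pf Choose the basis so that $\varrho(c)={\rm diag}(1,-1)$. The matrices $n_1=e$, $n_2=f$, $n_3=e+h-f$ are conjugate and form a basis of $\g$.

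(a) A {\it type} is a pair $(i,s)$ with $1\le i\le3$ and $s\in\mathcal S$. Attach to it the matrix $u=1+sn_i$, which acts trivially on $V$, and an element $\gamma\in G_0$ with $\varrho(\gamma)=u$ mod $J$. Attach to it also the subgroup
$$\mathfrak b=Jn_i+sJ'h\quad(i=1,2),\qquad\mathfrak b=Jn_3\quad(i=3).$$
For $\alpha\in J$ and $\beta\in J'$ we have $(1+\alpha e+s\beta h)x(s)=y(-\beta)x(s+\alpha)y(\beta)$, and $y(\beta)$ commutes with $1+V$. Using this identity and its transpose, we see that for $q\equiv1$ mod $p^m$,
\begin{equation}\label{test}
\sigma_q\mapsto(1+a)u,\quad\tau_q\mapsto1+X\qquad(a\in\mathfrak b,\ X\in Jn_i)
\end{equation}
is special with parameter in $s+J$.

{\it A first solution.} Consider the functionals $\phi\mapsto\phi(g)(X)$ on $H^1(G_\Sigma,V^*)$, with $g\in G_1$ and $X\in\bigcup Jn_i$. Their common kernel is the group of inflated classes, so $-o$ is a sum of such functionals. Also $\phi(g)=\phi(g\gamma)-\phi(\gamma)$. We can therefore write
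$$-o(\phi)=\sum_{k=1}^r\phi(g_k)(X_k),$$
where each index $k$ has a type, with attached data $u_k,\gamma_k,\mathfrak b_k$, and where $g_k\in G_1\gamma_k$ and $X_k$ lies in the corresponding $Jn_i$. By adding cancelling pairs of terms, we arrange that each type $(i,s)$ occurs with each $X\in Jn_i$. Then the $X_k$ generate the group $V$.

Let $E_0$ be a finite Galois extension of $\Q$, unramified outside $\Sigma$ and containing $\mu_{p^m}$, through whose Galois group $\varrho$, $\delta:G\to\Lambda^\times$ and all cocycles $G_\Sigma\to V^*$ factor. Choose a list $Q_1$ of $r$ distinct new primes whose Frobenius elements in $E_0$ are the $g_k$. At the $k$-th prime prescribe the lift $\sigma\mapsto u_k$, $\tau\mapsto1+X_k$. By (\ref{tame}) the new obstruction vanishes on the classes unramified at $Q_1$. So it can be cancelled by changing these lifts by unramified cocycles.

We obtain a solution $\varrho_1$ satisfying the case $j=1$ of the following condition, in which $\sigma_{j,k},\tau_{j,k}$ belong to the $k$-th prime of $Q_j$ and $a_j\in V^r$:
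$$\varrho_j\hbox{ is unramified outside }\Sigma\cup Q_j,$$
$$\varrho_j(\tau_{j,k})=1+X_k,\qquad\varrho_j(\sigma_{j,k})=(1+a_{j,k})u_k.$$

{\it Linear algebra.} Let $*$ be the involution $c\mapsto-c$ of the group ring $\Z[c]$. For $\nu\in M_r(\Z[c])$ put $(\nu X)_k=\sum_l\nu_{kl}X_l$ and $(\nu^*X)_l=\sum_k\nu_{kl}^*X_k$. We claim that $\nu\mapsto(\nu X,\nu^*X)$ maps onto $(\prod_kV/\mathfrak b_k)^2$.

A character of the cokernel consists of characters $\beta_k,\beta'_k$ of $V/\mathfrak b_k$ with
$$\beta_k(X_l)=-\beta'_l(X_k),\qquad\beta_k(cX_l)=\beta_l'(cX_k).$$
By the first relation there is a biadditive form $b$ on $V$ with $b(X_k,\cdot)=\beta_k$ and $b(\cdot,X_l)=-\beta'_l$. By the second, $b(cv,cw)=-b(v,w)$. So $b$ vanishes on each of the eigenspaces $Jh$ and $Je+Jf$ of $c$. For $X\in Je\cup Jf$, both $b(X,\cdot)$ and $b(\cdot,X)$ kill $sJ'h$ for every $s\in\mathcal S$, and hence kill $Jh$. Thus $b=0$, proving the claim.

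{\it A sequence of solutions.} Suppose $Q_j$ and $\varrho_j$ have been constructed, and put $\Sigma_j=\Sigma\cup Q_1\cup\dots\cup Q_j$. By the claim, choose $\nu=\nu_j$ such that
\begin{equation}\label{nu}
a_j+\tfrac12\nu_jX\quad\hbox{and}\quad a_j+\tfrac12\nu_j^*X\quad\hbox{lie in }\textstyle\prod_k\mathfrak b_k.
\end{equation}
Let $E_j\supset E_{j-1}$ be finite Galois over $\Q$, unramified outside $\Sigma_j$, and such that $\varrho_j$ and all cocycles $G_{\Sigma_j}\to V^*$ factor through its Galois group. Choose a list $Q_{j+1}$ of new primes with
$$\sigma_{j+1,k}=\sigma_{j,k}\prod_l\tau_{j,l}^{\nu_{kl}}\quad\hbox{in }{\rm Gal}(E_j/\Q),$$
where $\tau^{a+a'c}$ means $\tau^ac\tau^{a'}c^{-1}$.

Consider the local classes that are trivial on $\Sigma_{j-1}$ and satisfy
$$z(\tau_{j,l})=-X_l,\qquad z(\sigma_{j,l})=(\nu^*X)_l,\qquad z(\tau_{j+1,k})=X_k.$$
By (\ref{tame}), their total pairing with $\phi\in H^1(G_{\Sigma_j},V^*)$ is
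$$\sum_{k,l}\big(\nu_{kl}\phi(\tau_{j,l})\big)(X_k)-\sum_l\phi(\tau_{j,l})\big((\nu^*X)_l\big).$$
This is $0$ because $\varepsilon(c)=-1$. By Poitou--Tate duality, for suitable values $z(\sigma_{j+1,k})$ these classes come from a cocycle $z$ of $G_{\Sigma_{j+1}}$. Put $\varrho_{j+1}=(1+z)\varrho_j$. This continues the sequence, and for all $i<j$ we have
\begin{equation}\label{cross}
\begin{aligned}
\varrho_j(\sigma_{i,k})&=(1+a_{i,k}+(\nu_i^*X)_k)u_k,\\
\varrho_i(\sigma_{j,k})&=(1+a_{i,k}+(\nu_iX)_k)u_k.
\end{aligned}
\end{equation}
Indeed, both formulas hold for $j=i+1$. The later cocycles vanish on the decomposition groups at $Q_i$, and $\sigma_{j,k}=\sigma_{i+1,k}$ on $E_i$.

As $V^r$ is finite, $a_i=a_j$ for some $i<j$. Write $\varrho_j=(1+w)\varrho_i$. Then $(1+\frac12w)\varrho_i$ is a solution unramified outside $\Sigma\cup Q_i\cup Q_j$. By (\ref{nu}) and (\ref{cross}) it has the form (\ref{test}) at every prime of $Q_i\cup Q_j$.

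(b) Let $\varrho_0$ be a solution unramified outside $\Sigma$, and enlarge $E_0$ to split it. Let the $X_k$ run through $\bigcup Jn_i$, and construct the same sequence with all $g_k=1$, $u_k=1$ and $\nu_j=0$. The resulting cocycle $w$ is a coboundary at each prime of $\Sigma$. At the $k$-th primes of $Q_i$ and $Q_j$ it has $w(\sigma)=0$ and $w(\tau)=\mp X_k$. These $\tau$ lie in $G_0$, so $(1+w)\varrho_0$ is as required. \done

\subsection*{Step 3}

\begin{prop}
There is a $T$-full representation $\rho_{14}:G\to GL_2(D/T^{14})$, congruent to $\rho$ mod $T$, which is conjugate to $r_v$ mod $T^{14}$ at each $v\in S$ and is unramified or special at every other prime.
\end{prop}

\pf Put $A_0=D/T^{14}$ and view $\rho$ over $A_0$. Let $\Lambda_{K,n}=A_0[t_1,\dots,t_n]/\mathfrak t^K$, where $\mathfrak t=(t_1,\dots,t_n)$. We prove the following for all $K\ge2$ and $n\ge1$.

\begin{quote}
$(P_{K,n})$: There is a $\mathfrak t$-full representation over $\Lambda_{K,n}$, equal to $\rho$ mod $\mathfrak t$, which is conjugate to $\rho|_{G_v}$ at each $v\in S$ and is unramified or special elsewhere.
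\end{quote}

\noindent The proposition follows from $(P_{14,1})$ by putting $t_1=T$. Lemma 2(b) gives $(P_{2,n})$. Assume now that $(P_{K,n})$ holds for all $n$.

A representation $\varrho$ as in $(P_{K,n})$ gives a lifting problem for $\Lambda_{K+1,n}$ and $J=\mathfrak t^K$. We use the constant lifts at $S$ and special lifts at the other ramified primes. The hypotheses of Lemma 2(a) hold with $\mathcal S=\{t_1,\dots,t_n\}$ and $J'=\mathfrak t^{K-1}$, except perhaps for the vanishing of the restriction $\bar o$ of $o$ to inflated classes. So it suffices to find, for each $n$, such a problem with $\bar o=0$.

Put $W=\g(A_0)$, so that $V=W\otimes{\rm Sym}^K\Z_p^n$. By fullness, $\Gamma$ is an extension of the fixed group $\Gamma_0=G/(G_0\cap\ker\rho)$ by $SL_2(\mathfrak t)$. The latter acts trivially on $V^*$ and has abelianisation $W\otimes\Z_p^n$. Dualising inflation--restriction gives an exact sequence
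\begin{equation}\label{infres}
C_2\otimes\Z_p^n\otimes{\rm Sym}^K\Z_p^n\longrightarrow H^1(\Gamma,V^*)^\vee\longrightarrow C_1\otimes{\rm Sym}^K\Z_p^n.
\end{equation}
Here $C_1=H^1(\Gamma_0,W^*)^\vee$ and $C_2=W\otimes_{\Z_p}W(-1)$ are finite groups independent of $n$.

Let $\lambda\in\Z_p^r$ have a unit coordinate. The substitution $t_{j,l}\mapsto\lambda_lt_j$ is a surjection $\Lambda_{K+1,nr}\to\Lambda_{K+1,n}$. It carries a lifting problem of the above kind to another one, compatibly with $\bar o$ and with (\ref{infres}).

The image of a given element of either outer group of (\ref{infres}) is a homogeneous polynomial in $\lambda$, of degree $K+1$ or $K$. Its coefficients lie in a finite group that depends on $n$ but not on $r$. By Brauer's theorem [Br], a given number of forms of given degree over $\Q_p$ have a common non-trivial zero once the number of variables is large enough. So, for $r$ large in terms of $n$, any one element is killed by some substitution.

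Now start with sufficiently many variables and substitute twice. The first substitution kills the image of $\bar o$ in the right-hand group. Then $\bar o$ comes from an element of the left-hand group, and the second substitution kills that element. This leaves a problem in $n$ variables with $\bar o=0$. \done

\subsection*{Step 4}

\begin{lemma}
Let $\Lambda$ be a finite quotient of $D$, let $\varrho:G\to GL_2(\Lambda)$ be $T$-full, and put $\Gamma=G/(G_0\cap\ker\varrho)$. For every $\Lambda$-module $Y$, the group $H^1(\Gamma,\g\otimes Y(1))$ is killed by $T^4$.
\end{lemma}

\pf Take $\varrho(c)={\rm diag}(1,-1)$, and regard $SL_2(T\Lambda)$ as a normal subgroup of $\Gamma$ on which $\varepsilon$ is trivial. Let $\Theta$ be its diagonal subgroup, which commutes with $c$. Because of the twist, $c$ acts by $-1$ on $Yh$ and trivially on $Ye+Yf$. The element $\theta={\rm diag}(1+T,(1+T)^{-1})$ fixes $Yh$, and $\theta-1$ acts on $Ye$ and $Yf$ as $T$ times a unit.

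Let $\phi$ be a cocycle. After multiplying by $T$ and subtracting a coboundary, we have $\phi(\theta)\in Yh$. For $g\in\Theta\cup\{c\}$, the identity $(g-1)\phi(\theta)=(\theta-1)\phi(g)$ shows that $T\phi(g)\in Yh$. Multiply $\phi$ by $T$ again. For $g\in\Theta$ we then get
$$-2\phi(g)=(c-1)\phi(g)=(g-1)\phi(c)=0.$$
Subtracting the coboundary of $-\phi(c)/2$, we also get $\phi(c)=0$. Now $\phi$ is equivariant for conjugation by $\Theta$ and by $c$.

For $a\in T\Lambda$ write $\phi(x(a))=\alpha(a)e+\beta(a)h+\gamma(a)f$. Since $cx(a)c^{-1}=x(a)^{-1}$, we have
$$c\cdot\phi(x(a))=-x(-a)\cdot\phi(x(a)).$$
The coefficients of $f$ give $\gamma(a)=0$, and those of $e$ then give $\alpha(a)=-a\beta(a)$. As $\gamma=0$, the function $\beta$ is additive. Conjugation by $\theta$ gives $\beta((1+T)^2a)=\beta(a)$, so $\beta$ vanishes on $T^2\Lambda$.

Thus $\phi$ vanishes on $x(T^2\Lambda)$, likewise on $y(T^2\Lambda)$, and on $\Theta$. It therefore vanishes on the normal subgroup $SL_2(T^2\Lambda)$ and takes values in its invariants. These invariants are killed by $T^2$. \done

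Let $S'$ be the union of $S$ and the primes ramified in $\rho_{14}$. For $v\in S'\setminus S$ choose a special lift $r_v$ of $\rho_{14}|_{G_v}$ to $D$ whose parameter is a non-zero-divisor. This can be arranged by adding an integer multiple of $T^{14}$ to the parameter.

\begin{prop}
For every $N\ge14$ there is a $T$-full $\rho_N:G\to GL_2(D/T^N)$, congruent to $\rho$ mod $T$, which is conjugate to $r_v$ mod $T^N$ at each $v\in S'$. At every other prime it is unramified or special with parameter $T^5$ times a unit.
\end{prop}

\pf Suppose $\rho_N$ is given. At $S'$ and at the other ramified primes, choose lifts of it to $D$ of the stated kind. They define a lifting problem for $(D/T^{N+5},(T^N))$, with obstruction $o_1$. They also define one for $(D/T^{N+1},(T^{N-4}))$ and the representation $\rho_N$ mod $T^{N-4}$, with obstruction $o_2$.

In both problems $V\simeq\g(D/T^5)$, and the natural map from the first $V$ to the second is multiplication by $T^4$. Hence $o_2(\phi)=o_1(T^4\phi)$, and $o_2$ vanishes on inflated classes by Lemma 3. Apply Lemma 2(a) with $\mathcal S=\{T^5\}$ and $J'=(T^{N-9})$. The condition $J'J=0$ holds because $N\ge14$. The solution is $\rho_{N+1}$. It is full because it agrees with $\rho_N$ mod $T^2$. \done

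\subsection*{Step 5}

Let $O$ be the ring of integers of a finite extension $E$ of $\Q_p$, with a map $D\to O$. Let $\varpi$ be any non-zero element of its maximal ideal. Put $d=3$ for $v\ne p$ and $d=4$ for $v=p$.

We call $r:G_v\to GL_2(O)$ {\it $b$-smooth} if it is the member at $\xi=0$ of a continuous family $\Phi_\xi:G_v\to GL_2(O\langle\xi_1,\dots,\xi_d\rangle)$ with the following properties.
\begin{itemize}
\item The $d$ cocycles $(\partial\Phi/\partial\xi_i)|_{\xi=0}\,r^{-1}$ are linearly independent, and their $E$-span contains the coboundaries.
\item Their $O$-span contains $\varpi^bZ_v$, where $Z_v$ is the lattice of $\g(O)$-valued cocycles in their $E$-span.
\item If $v=p$, every member of the family is good.
\end{itemize}

A good point is $b$-smooth for some $b$. Indeed, by the facts in Step 1 the nearby good $E$-points (of the same inertial type if $v=p$) form an analytic manifold of dimension $d+1$. It is locally stable under conjugation and unramified twists, and the determinant is locally constant on inertia. Fixing the determinant removes one dimension, and we take a sufficiently small chart.

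A special representation with parameter $s$ is $b$-smooth as soon as $s$ divides $\varpi^b$. For the family, replace $s,s'$ in (\ref{special}) by $s+\xi_1,s'+\xi_2$ and conjugate by $y(\xi_3)$. The tangent space contains the coboundaries, since conjugation by upper triangular matrices only changes $s$ and $s'$. The entries $\Phi(\sigma_q)_{12}$, $\Phi(\tau_q)_{12}$, $\Phi(\sigma_q)_{11}$ have differentials $d\xi_1$, $d\xi_2$, $s\,d\xi_3$ up to units. This gives the other conditions.

\begin{prop}
Given $O$, $\varpi$ and $b\geq1$, there is an integer $M$ with the following property. Let $\Sigma\supset S$ be any finite set of primes. Let $\varrho:G_\Sigma\to GL_2(O/\varpi^M)$ be $\varpi$-full, and suppose that $\varrho|_{G_v}$ has a $b$-smooth lift for each $v\in\Sigma$. Then $\varrho$ is congruent mod $\varpi^2$ to a finitely ramified $G\to GL_2(O)$ whose restriction to each $G_v$, $v\in\Sigma$, belongs to the corresponding family.
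\end{prop}

\pf By Lazard's comparison theorem [L] and Whitehead's lemmas, the groups $H^i(SL_2(\varpi O),\g(O))$ are finite for $i=1,2$. So there is a $\kappa$ such that $\varpi^{\kappa-1}$ kills $H^1(SL_2(\varpi O),\g(O/\varpi^j))$ for all $j$. Put
$$n=2\kappa+18,\qquad M=2n+2b,\qquad P=|O/\varpi|.$$
For $j\le n$ let $W_j=\g(O/\varpi^j)$, with $G$ acting through $\varrho$. The trace form gives $W_j^*\simeq W_j(1)$. The invariants of $SL_2(\varpi O)$ in these modules are killed by $\varpi$. Thus $|H^0(G,W_j^*)|\le P^3$. Also $\varpi^\kappa$ kills every class in $H^1(G,W_n)$ or $H^1(G,W_n^*)$ that vanishes on $G_1=G_0\cap\ker\varrho$.

Let $\mathcal Z_j$ be the group of cocycles $G_\Sigma\to W_j$ whose restriction to $G_v$ lies in $Z_v/\varpi^j$ for all $v\in\Sigma$. Let $\Sel_j$ be its image in cohomology and $\Sel_j^*$ the dual Selmer group. In Wiles' formula ([W], Proposition 1.6) the local factors are $P^j$ at $p$, $P^{-j}$ at $\infty$ by oddness, and $1$ elsewhere. Therefore
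\begin{equation}\label{GW}
|\mathcal Z_j|=P^{3j}\,|\Sel_j^*|\,/\,|H^0(G,W_j^*)|.
\end{equation}

{\it If $\varpi^j\Sel_n=0$ then $\varpi^{j+6}\Sel_n^*=0$.} To see this, note that $\mathcal Z_j\simeq\mathcal Z_n[\varpi^j]$. The module $\varpi^j\mathcal Z_n$ consists of coboundaries and is killed by $\varpi^{n-j}$, so it has order at most $P^{3(n-j)}$. Now (\ref{GW}) gives $|\Sel_n^*|\le P^3|\Sel_j^*|$. The natural map $\Sel_j^*\to\Sel_n^*$ has kernel of order at most $P^3$, hence cokernel of order at most $P^6$. The assertion follows.

{\it We can enlarge $\Sigma$ so that $\varpi^{n-1}\Sel_n^*=0$.} Suppose this group is not zero. Then there are $z\in\Sel_n$ and $\phi\in\Sel_n^*$, neither killed by $\varpi^{n-7}$. The subgroups $z(G_1)$ and $\phi(G_1)$ of $W_n$ are stable under $SL_2(\varpi O)$ and are not killed by $\varpi^{n-7-\kappa}$. A stable subgroup consisting of upper triangular matrices is killed by $\varpi^2$, as one sees by conjugating by $y(\pm\varpi)$. Since $n-9-\kappa=n/2$, the functions
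$$g\mapsto\varpi^{n/2}\,{\rm tr}(e\,z(g)),\qquad g\mapsto\varpi^{n/2}\,{\rm tr}(e\,\phi(g))$$
restrict to non-zero homomorphisms on $G_1$.

Take $\gamma\in G_0$ with $\varrho(\gamma)=x(\varpi)$. Each function vanishes on at most a third of $G_1\gamma$. By Chebotarev there is a prime $q\notin\Sigma$ such that both are non-zero at $\sigma_q$, with $\varrho(\sigma_q)=x(\varpi)$ and $q\equiv1$ mod $\varpi^M$. The special representation with $s=\varpi$, $s'=0$ is a $1$-smooth lift of $\varrho|_{G_q}$. Differentiating its family shows that $Z_q/\varpi^n$ consists of the cocycles with
$${\rm tr}(e\,z(\sigma_q))=0,\qquad z(\tau_q)\in(O/\varpi^n)e.$$

Pass from the unramified condition at $q$ to this one in two stages. First impose ${\rm tr}(e\,z(\sigma_q))=0$. This divides the order of the local condition by $P^n$, and that of $\Sel_n$ by more than $P^{n/2}$. By Wiles' formula it multiplies the order of $\Sel_n^*$ by less than $P^{n/2}$. Next allow $z(\tau_q)\in(O/\varpi^n)e$. On dual classes unramified at $q$ this imposes ${\rm tr}(e\,\phi(\sigma_q))=0$, so it divides the order of the dual group by more than $P^{n/2}$. Adding $q$ has therefore strictly decreased $|\Sel_n^*|$, and we repeat as long as necessary.

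{\it The limit.} Let $\mathcal C_v=\{\Phi_\xi:\xi\in\varpi^{n+b}O^d\}$. Taylor's formula shows that for $r\in\mathcal C_v$, $z\in Z_v$ and $N'\ge n+2b$,
\begin{equation}\label{taylor}
(1+\varpi^{N'}z)r\ \hbox{ is congruent mod $\varpi^{N'+n}$ to a member of }\mathcal C_v.
\end{equation}
Start with $\varrho_M=\varrho$. Suppose $\varrho_N:G_\Sigma\to GL_2(O/\varpi^N)$ has local lifts in the $\mathcal C_v$, and put $N'=N-n+1$. As in Proposition 2, the obstruction to lifting $\varrho_N$ mod $\varpi^{N'}$ to $O/\varpi^{N+1}$ with these local lifts is $\varpi^{n-1}$ times the obstruction to lifting $\varrho_N$ to $O/\varpi^{N+n}$. So it vanishes on $\Sel_n^*$, and it can be cancelled by changing the local lifts by elements of the $Z_v$.

Since $Z_v$ contains the coboundaries, (\ref{taylor}) shows that the resulting $\varrho_{N+1}$ again has local lifts in the $\mathcal C_v$. We have $\varrho_{N+1}\equiv\varrho_N$ mod $\varpi^{N-n+1}$, so the sequence converges. The sets $\mathcal C_v$ are compact, so the limit is as required. \done

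\noindent{\bf Proof of Theorem 3:} Let $\widetilde D=\prod O_i$ be the normalisation of $D$, and let $\varpi$ be a power of $p$ with $\varpi\widetilde D\subset TD$. Choose $b$ so that, in each $O_i$, the element $T^5$ divides $\varpi^b$ and the specialisations of the $r_v$, $v\in S'$, are $b$-smooth. Let $M_i$ be given by Proposition 3, and choose $N\geq14$ with $T^N\in\varpi^{M_i}O_i$ for all $i$. This order of choices is possible because $M_i$ does not depend on $\Sigma$.

The specialisation of $\rho_N$ to $O_i/\varpi^{M_i}$ satisfies the hypotheses of Proposition 3. So it agrees mod $\varpi^2$ with a finitely ramified $\rho^{(i)}:G\to GL_2(O_i)$ that is good at $p$. This representation is odd. It is absolutely irreducible, since $x(\varpi)$ and $y(\varpi)$ have no common stable line mod $\varpi^2$, even after extending scalars. The product $\rho'=(\rho^{(i)})$ agrees with $\rho_N$ modulo $\varpi\widetilde D\subset TD$. Hence it takes values in $GL_2(D)$ and reduces to $\rho$ mod $T$. \done

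\subsection*{$\rho$ is modular}

We use the odd regular case of the Fontaine--Mazur conjecture over $\Q$. It states that every irreducible, odd, finitely ramified $G\to GL_2(\overline\Q_p)$ that is de Rham at $p$ with distinct Hodge--Tate weights is a Tate twist of the representation of a newform. For $p>2$ this is a theorem, the outcome of work of many authors beginning with [W]. The last cases are in [P] for $p\ge5$ and in [Z] for $p=3$; see also the introduction of [T].

\vspace{3mm}

\noindent{\bf Proof of Theorem 1:} Both conclusions persist when $N$ is replaced by a multiple, so we may assume that $A$ is local. The representations $\rho^{(i)}$ above come from newforms of weight $2$. Thus they occur in $V_pJ_1(N)\otimes\overline\Q_p$ for some $N$. Since $D\to\prod O_i$ and $A\to D/TD$ are injective, $\rho$ is unramified outside $Np$. For the same reason, every integral polynomial relation among traces and determinants that holds for all the $\rho^{(i)}$ holds for $\rho$. This gives the homomorphism from the Hecke algebra.

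In the same way, $\Z_p[G]$ acts on $A^2$ through its image $\mathcal E$ in $\prod M_2(O_i)$. We show that every finite $\mathcal E$-module $M$ is a subquotient of the torsion of some $J_1(N)$. Write $M=L/L'$ with $L=\mathcal E^r$. The representation $L[1/p]$ is a direct sum of constituents of $V_pJ_1(N)$. After multiplying $N$ by a power of a new prime, the oldforms allow us to embed it in $V_pJ_1(N)$. Scale the embedding so that $L'\supset L_0=L[1/p]\cap T_pJ_1(N)$. Then $M$ is a quotient of $L/L_0\subset J_1(N)[p^\infty]$. \done

\noindent{\bf Proof of Theorem 2:} Necessity was noted before the statement. For sufficiency, take primary parts and let $M$ be a module of odd order that satisfies an Eichler--Shimura relation with data $A,d$. Let $t(g)\in A$ be the operator $g+d(g)g^{-1}$. Let $\overline G$ be a finite quotient of $G$ through which $d$ and the action on $M$ factor. Then $M$ is a module over the finite ring
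$$R=A[\overline G]/(g+d(g)g^{-1}-t(g))_{g\in\overline G}.$$
The map $A\to R$ is injective because $A$ acts faithfully on $M$. The $A$-linear anti-involution $g^\iota=d(g)g^{-1}$ descends to $R$, and $z+z^\iota\in A$ for all $z\in R$. It exchanges the idempotents $e_\pm=(1\pm c)/2$, from which it follows that $e_\pm Re_\pm=Ae_\pm\simeq A$.

Thus $R$ is a generalised matrix algebra of type $(1,1)$ over $A$, with trace $z+z^\iota$. By [BC], \S1.3, such an algebra embeds in $M_2(A')$ for a commutative $A$-algebra $A'$, with $e_\pm$ going to the diagonal idempotents. We may take $A'$ finitely generated. Finitely generated commutative rings are residually finite, so we may even take $A'$ finite.

The representation $G\to R^\times\to GL_2(A')$ is odd, and every element of $\Z[G]$ that it kills also kills $M$. So each primary part of $M$ is a module over a ring $\mathcal E$ as in the preceding proof, formed with the newforms for all local factors of $A'$ of that residue characteristic. \done

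\noindent{\bf Remarks:}

1. The first essential obstacle at $p=2$ is Lemma 3. Derivations of $\Lambda$ give cohomology classes of $SL_2(T\Lambda)$, and it is the action of $c$ on $\mu_p$ that removes them.

2. The local lifts chosen in Step 1 are preserved in Steps 3 and 4, and in Step 5 they move only within their families. This gives the following control of the level.

\begin{theorem}
In Theorem 1 let $A$ be local of residue characteristic $p>2$. The following can be arranged simultaneously:
\begin{itemize}
\item $N$ is prime to any given finite set of primes $\ell\ne p$ at which $\rho$ is unramified;
\item $N$ is prime to $p$, if $\rho$ is finite flat at $p$ and $\det\rho$ equals $\varepsilon$ on the inertia group at $p$;
\item $J_1(N)$ may be replaced by $J_0(N)$, if $\det\rho=\varepsilon$.
\end{itemize}
\end{theorem}

\pf Add the given primes $\ell$ to $S$, and replace $R_\ell$ by its unramified quotient. In the second case replace $R_p$ by its Fontaine--Laffaille quotient ([CHT], \S2.4.1). These rings are formally smooth over $W(k)$, of relative dimensions $4$ and $5$. We declare all their points good and take the families of Step 5 inside them. The twists in Lemma 1 are unramified at these primes. So the $\rho^{(i)}$ are unramified at the $\ell$ and, in the second case, crystalline at $p$. By local-global compatibility the levels of the newforms are prime to these primes. In the third case $\Delta$ is trivial and $\delta=\varepsilon$, so the newforms have trivial character. \done

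\section*{References}

{\parindent0pt\parskip2mm

[BC] Bella\"iche, J., Chenevier, G., {\it Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).

[Bo] B\"ockle, G., {\it On the density of modular points in universal deformation spaces}, Amer. J. Math. 123 (2001), 985--1007.

[BIP] B\"ockle, G., Iyengar, A., Pa\v{s}k\=unas, V., {\it On local Galois deformation rings}, Forum Math. Pi 11 (2023), e30.

[Br] Brauer, R., {\it A note on systems of homogeneous algebraic equations}, Bull. Amer. Math. Soc. 51 (1945), 749--755.

[CP] Camporino, M., Pacetti, A., {\it Congruences between modular forms modulo prime powers}, arXiv:1312.4925.

[CHT] Clozel, L., Harris, M., Taylor, R., {\it Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008), 1--181.

[D] Deo, S., {\it On density of modular points in pseudo-deformation rings}, Int. Math. Res. Not. (2023).

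[EP] Emerton, M., Pa\v{s}k\=unas, V., {\it On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras}, J. \'Ec. polytech. Math. 7 (2020), 337--371.

[FKP1] Fakhruddin, N., Khare, C., Patrikis, S., {\it Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations}, Duke Math. J. 170 (2021), 3505--3599.

[FKP2] Fakhruddin, N., Khare, C., Patrikis, S., {\it Lifting and automorphy of reducible mod $p$ Galois representations over global fields}, Invent. Math. 228 (2022), 415--492.

[HR] Hamblen, S., Ramakrishna, R., {\it Deformations of certain reducible Galois representations II}, Amer. J. Math. 130 (2008), 913--944.

[K] Khare, C., {\it Modularity of $p$-adic Galois representations via $p$-adic approximations}, arXiv:math/0210296.

[KLR] Khare, C., Larsen, M., Ramakrishna, R., {\it Constructing semisimple $p$-adic Galois representations with prescribed properties}, Amer. J. Math. 127 (2005), 709--734.

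[KR] Khare, C., Ramakrishna, R., {\it Lifting torsion Galois representations}, arXiv:1409.1834.

[KW] Khare, C., Wintenberger, J.-P., {\it Serre's modularity conjecture I, II}, Invent. Math. 178 (2009), 485--586.

[Ki] Kisin, M., {\it Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008), 513--546.

[L] Lazard, M., {\it Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).

[N] Nekov\'a\v{r}, J., {\it Selmer complexes}, Ast\'erisque 310 (2006).

[NSW] Neukirch, J., Schmidt, A., Wingberg, K., {\it Cohomology of number fields}, second edition, Springer, 2008.

[NP] Nikoloski, S., Patrikis, S., {\it Lifting mod $p^n$ Galois representations}, arXiv:2610.23579.

[P] Pan, L., {\it The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022), 1031--1169.

[R] Ramakrishna, R., {\it Deforming Galois representations and the conjectures of Serre and Fontaine--Mazur}, Ann. of Math. 156 (2002), 115--154.

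[S] Shotton, J., {\it The Breuil--M\'ezard conjecture when $l\ne p$}, Duke Math. J. 167 (2018), 603--678.

[T] Thorne, J., {\it Towards the Fontaine--Mazur conjecture for $GL_2$}, arXiv:2608.07186.

[W] Wiles, A., {\it Modular elliptic curves and Fermat's last theorem}, Ann. of Math. 141 (1995), 443--551.

[Z] Zhang, X., {\it On the Fontaine--Mazur conjecture for $p=3$}, preprint.

}

\end{document}
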